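\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sc}{\operatorname{Scal}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\hes}{\operatorname{Hess}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\dd}{\,d}

\begin{document}
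\title[Gromov's waist conjecture]{Random Lipschitz maps and Gromov's waist conjecture for nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov conjectured that a complete $n$-manifold with scalar curvature at least one admits a map to an $(n-2)$-dimensional polyhedron whose fibers have diameter and area at most $C_n$. We prove this in every dimension when the Ricci curvature is nonnegative, or slightly negative, without any noncollapsing hypothesis. We also prove the width--volume inequality under a lower Ricci bound in every codimension. Both results come from a multiscale random Lipschitz map that pushes the volume forward to a measure of bounded density.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete connected Riemannian manifold with $\Sc\ge1$. Gromov has proposed that $M$ should look like a family of surfaces of bounded size, parametrized by a space of dimension $n-2$. Two predictions of this picture, both raised in \cite[\S2.A]{Gro1986}, were confirmed in 2026. The first is that $\Ric\ge0$ implies
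\begin{equation}\label{eq:growth}
\Vol B(x,R)\le C_nR^{n-2},\qquad x\in M,\ R>0.
\end{equation}
Ge \cite{Ge2026} proved this for noncompact $M$ using the heat-kernel Fisher metric and Nash entropy. Independent proofs are due to Antonelli \cite{Ant2026}, whose statement includes compact $M$, and to Kong and Zhu \cite{KZ2026}; see also \cite{Koi2026}. The second prediction is a map to an $(n-2)$-complex with fibers of bounded diameter. Antonelli obtained it for noncollapsed manifolds of almost nonnegative Ricci curvature, and the preprint \cite{OAI2026} obtains it with no assumption on the Ricci curvature.

Neither result controls the area of the fibers. Gromov's \emph{waist conjecture} \cite{Gro2023} asks for a map $\Phi\colon M\to P^{n-2}$ with
\[
\diam\Phi^{-1}(p)\le C_n,\qquad \operatorname{Area}\Phi^{-1}(p)\le C_n\qquad\text{for all }p\in P.
\]
For $n=3$ it was proved by Liokumovich and Maximo \cite{LM2023} for closed manifolds, and by Liokumovich and Wang \cite{LW2026} for complete ones. For $n\ge4$ we know of no earlier area bound, even under $\Ric\ge n-1$.

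We prove the conjecture under the hypotheses of \eqref{eq:growth}, and slightly beyond them. Write $B(\Sigma,r)$ for the $r$-neighborhood of a set $\Sigma$, and $\HH^k$ for Hausdorff measure.

\begin{theorem}\label{thm:main}
For each $n\ge3$ there are $\delta_n>0$ and $C_n<\infty$ with the following property. Let $(M^n,g)$ be complete and connected, with
\[
\Ric\ge-\delta_n,\qquad \Sc\ge1.
\]
Then there are a locally finite simplicial complex $P$ of dimension at most $n-2$ and a continuous map $\Phi\colon M\to P$ such that every fiber $\Sigma=\Phi^{-1}(p)$ satisfies
\begin{equation}\label{eq:waist}
\diam\Sigma\le C_n,\qquad \HH^2(\Sigma)\le C_n,
\end{equation}
and
\begin{equation}\label{eq:tube}
\Vol B(\Sigma,r)\le C_nr^{n-2},\qquad 0<r\le1.
\end{equation}
If $\Ric\ge0$, then \eqref{eq:tube} holds for all $r>0$.
\end{theorem}

The model is the projection $S^2\times\R^{n-2}\to\R^{n-2}$, for which $\Vol B(\Sigma,r)$ is a constant multiple of $r^{n-2}$. Thus the volume growth conjecture and the waist conjecture are the two ends, $r\to\infty$ and $r\to0$, of one estimate. The range $r\ge1$ is a direct consequence of \eqref{eq:growth}, which is used nowhere else. The waist conjecture without a Ricci hypothesis is not settled here.

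The part of the argument that controls area uses no scalar curvature and works in every codimension. It gives our second result, in which $|U|$ denotes Lebesgue measure.

\begin{theorem}\label{thm:width}
Let $(M^n,g)$ be complete and connected with $\Ric\ge-(n-1)\kappa^2$, where $\kappa\ge0$. Let $\Omega\subset M$ be a nonempty open set of finite volume, let $1\le k\le n-1$, and put
\[
W=\Vol(\Omega)^{k/n}+\kappa^{n-k}\Vol(\Omega).
\]
Then there is a $1$-Lipschitz map $F\colon M\to\R^{n-k}$ such that
\begin{equation}\label{eq:width}
\Vol(\Omega\cap F^{-1}(U))\le C_nW|U|,\qquad \HH^k(\Omega\cap F^{-1}(y))\le C_nW
\end{equation}
for every Borel set $U\subset\R^{n-k}$ and every $y\in\R^{n-k}$.
\end{theorem}

\begin{corollary}\label{cor:minimal}
If $M^n$ is closed and $\Ric\ge0$, then for every $1\le k\le n-1$ it contains a nonzero stationary integral $k$-varifold of mass at most $C_n\Vol(M)^{k/n}$.
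\end{corollary}

For domains in $\R^n$, the bound on the fibers in Theorem~\ref{thm:width} is Guth's width--volume inequality \cite{Gut2007}. Under a Ricci bound, the case $k=n-1$ is due to Glynn-Adey and Liokumovich \cite{GL2017} and to Sabourau \cite{Sab2017}. Liokumovich and Zhou \cite{LZ2018} treated $k=1$ for closed three-manifolds with $\Ric>0$. To our knowledge the other cases were open. By scaling, the exponent $k/n$ is the only possible one when $\kappa=0$, and the examples of \cite{PS2016} show that the curvature assumption cannot be dropped.

Here is the idea of the proofs. Suppose that a Lipschitz map $F\colon M\to\R^m$ pushes the volume forward to a measure of bounded density. Then the $r$-neighborhood of \emph{every} fiber has volume $O(r^m)$, so every fiber has bounded $(n-m)$-dimensional measure. We construct such a map as a sum of independent random bumps. At scale $r$ the bumps have height $r^{1+\alpha}$, so the sum is Lipschitz. A ball of radius $r$ has volume at most $Cr^n$, and it is spread over a region of $\R^m$ of measure about $r^{(1+\alpha)m}$. When $(1+\alpha)m<n$, no single ball contributes much to the density. The fluctuations of the density are then summable over the scales, uniformly in the target point. Only the Bishop--Gromov inequality is used, so collapsing causes no difficulty.

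The random sum can be added to any bounded map. For Theorem~\ref{thm:main} we add it to a Lipschitz map $f\colon M\to[0,1]^{n-2}$ for which preimages of small sets fall into well-separated pieces of bounded diameter. A bound on Urysohn width does not provide such a map, since it gives no control of the Lipschitz constant. We obtain $f$ from a packing estimate: when $\Sc$ is very large, a unit ball contains far fewer than $a^{1-n}$ points at mutual distance $a$. This is where scalar curvature enters.

Several ingredients have a history. Multiscale sums of bumps go back to Assouad \cite{Ass1983}. Bounded densities for rough random fields belong to the theory of local times \cite{GH1980}, and our martingale estimate is of the kind developed by Shmerkin and Suomala \cite{SS2018}. Lemma~\ref{lem:nosplit} is due to Antonelli \cite{Ant2026}, and the same Weitzenb\"ock mechanism drives Ge's proof of \eqref{eq:growth}. Counting points by their patterns of good scales is the method of Cheeger and Naber \cite{CN2013}. The passage from packing bounds to separated covers follows Le Donne and Rajala \cite{LR2015}.

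Section~2 constructs the random maps and proves the density estimate. Section~3 proves the packing estimate. Section~4 builds the functions that make up $f$, and the complex $P$. The results above are deduced in Section~5.

\section{The random maps}

\subsection{Notation and conventions}
Manifolds are smooth, complete, connected and without boundary. Balls are closed unless stated otherwise. The letter $C$ denotes a constant that may change from line to line. It depends only on the dimension unless stated otherwise. A set is \emph{$r$-separated} if distinct points are at distance at least $r$. An \emph{$r$-net} is a maximal $r$-separated set, so every point is at distance less than $r$ from it.

Suppose that $\Ric\ge-(n-1)$. By Bishop--Gromov comparison there is an integer $K=K(n)$ such that, for $0<r\le1$,
\begin{equation}\label{eq:BG}
\begin{gathered}
\Vol B(x,r)\le Cr^n,\\
\#\bigl(Z\cap B(x,10r)\bigr)\le K\quad\text{for every $r$-separated set $Z$.}
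\end{gathered}
\end{equation}
By greedy coloring, such a set $Z$ can be colored with $K$ colors so that distinct points of the same color are more than $10r$ apart.

The following lemma converts a density bound into a bound for all fibers.

\begin{lemma}\label{lem:fibers}
Let $1\le m\le n-1$, let $\Omega\subset M$ be open, and let $F\colon M\to\R^m$ be $L$-Lipschitz. Suppose that $\Vol(\Omega\cap F^{-1}(U))\le W|U|$ for all Borel sets $U$. Then $\HH^{n-m}(\Omega\cap F^{-1}(y))\le CL^mW$ for every $y\in\R^m$.
\end{lemma}
\begin{proof}
It suffices to bound the measure of a compact set $E\subset\Omega\cap F^{-1}(y)$. For small $\varepsilon$ we have $B(E,\varepsilon)\subset\Omega\cap F^{-1}(B(y,L\varepsilon))$, and every $\varepsilon$-ball centered on $E$ has at least half the Euclidean volume. Hence a maximal subset of $E$ with mutual distances greater than $2\varepsilon$ has at most $CL^mW\varepsilon^{m-n}$ points. The balls of radius $2\varepsilon$ about these points cover $E$. Let $\varepsilon\to0$.
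\end{proof}

The goal of this section is the next theorem.

\begin{theorem}[Bounded density]\label{thm:density}
Suppose that $\Ric\ge-(n-1)$. Let $1\le m\le n-1$, and let $f\colon M\to[0,1]^m$ be continuous. Call $F\colon M\to\R^m$ a \emph{small perturbation} of $f$ if $|F-f|\le\frac1{10}$ and $\Lip(F-f)\le\frac1{10}$.
\begin{enumerate}
\item For every Borel set $A\subset M$ of finite volume there is a small perturbation $F$ with
\[
\Vol(A\cap F^{-1}(U))\le C(1+\Vol A)|U|\qquad\text{for all Borel sets }U.
\]
\item There is a small perturbation $F$ with
\[
\Vol(B(x,1)\cap F^{-1}(U))\le C|U|\qquad\text{for all $x\in M$ and all Borel sets }U.
\]
\end{enumerate}
\end{theorem}

\subsection{The multiscale field}
For $j\ge0$ put
\[
r_j=2^{-j},\qquad \ell_j=c\,r_j^{1+\alpha},\qquad \alpha=\frac1{2n},
\]
where $c=c(n)$ is determined by $K\sum_j\ell_j/r_j=\frac1{10}$. Since $n-(1+\alpha)m>\frac12$, we have
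\begin{equation}\label{eq:subcritical}
r_j^n\,\ell_{j+1}^{-m}\le C2^{-j/2}.
\end{equation}
Choose an $r_j$-net $Z_j$. For $z\in Z_j$ let
\[
\varphi_{j,z}(x)=\min\bigl\{1,\ \bigl(2-d(x,z)/r_j\bigr)_+\bigr\}.
\]
This function equals one on $B(z,r_j)$, is supported in $B(z,2r_j)$, and is $r_j^{-1}$-Lipschitz.

Fix a smooth probability density $\psi$ supported in the unit ball of $\R^m$. Let $\xi_{j,z}$, for $j\ge0$ and $z\in Z_j$, be independent random vectors in that ball with density $\psi$. Define
\[
Y_j=\ell_j\sum_{z\in Z_j}\varphi_{j,z}\,\xi_{j,z},\qquad
F_j=f+\sum_{i<j}Y_i,\qquad F=f+\sum_{i\ge0}Y_i.
\]
By \eqref{eq:BG}, and because $M$ is a length space, $|Y_j|\le K\ell_j$ and $\Lip Y_j\le K\ell_j/r_j$. So $F$ is a small perturbation of $f$ for all values of the $\xi_{j,z}$.

For each $x$ and $j$ there is $z\in Z_j$ with $\varphi_{j,z}(x)=1$. Thus the tail $\sum_{i\ge j}Y_i(x)$ is the sum of $\ell_j\xi_{j,z}$ and an independent random vector. Its law therefore has a smooth density $p_j(x,\cdot)$, supported in the ball of radius $K\sum_{i\ge j}\ell_i$ about the origin, and
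\begin{equation}\label{eq:tail}
0\le p_j\le C\ell_j^{-m},\qquad |\nabla_yp_j|\le C\ell_j^{-m-1}.
\end{equation}
Independence of the levels gives
\begin{equation}\label{eq:convolution}
p_j(x,y)=\E\,p_{j+1}\bigl(x,y-Y_j(x)\bigr).
\end{equation}

\subsection{The expected density}
For a Borel set $A$ of finite volume let
\[
W_A=\sup_{|U|>0}\frac{\Vol(A\cap F^{-1}(U))}{|U|}.
\]
The supremum may be taken over half-open dyadic cubes, so $W_A$ is a random variable.

\begin{proposition}\label{prop:expected}
$\E W_A\le C(1+\Vol A)$.
\end{proposition}
\begin{proof}
Set
\[
L_j(y)=\int_Ap_j\bigl(x,y-F_j(x)\bigr)\dd\Vol_x,\qquad S_j=\max_yL_j(y).
\]
Each $L_j$ is supported in $[-1,2]^m$. By \eqref{eq:tail},
\begin{equation}\label{eq:Lbounds}
S_0\le C\Vol A,\qquad \Lip L_j\le C\ell_j^{-m-1}\Vol A.
\end{equation}
Let $\E_j$ denote expectation conditioned on the variables $\xi_{i,z}$ with $i<j$.

\smallskip
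\noindent\emph{Step 1: One target point.}
Fix $j$ and $y$. Partition $A$ into Borel sets $A_z\subset B(z,r_j)$, $z\in Z_j$. Then $L_{j+1}(y)=\sum_zX_z$, where
\[
X_z=\int_{A_z}p_{j+1}\bigl(x,y-F_j(x)-Y_j(x)\bigr)\dd\Vol_x.
\]
By \eqref{eq:BG}, \eqref{eq:subcritical}, \eqref{eq:tail} and \eqref{eq:convolution}, there is $b=b(n)$ such that
\[
0\le X_z\le b\,2^{-j/2},\qquad \sum_z\E_jX_z=L_j(y).
\]
Among the variables of level $j$, the quantity $X_z$ involves only the $\xi_{j,z'}$ with $d(z,z')\le3r_j$. Color $Z_j$ as in Section~2.1. The $X_z$ of any one color are then conditionally independent.

Take $\lambda=2^{j/4}/(Kb)$, so that $0\le\lambda KX_z\le2^{-j/4}$. Since $e^u\le1+u+u^2$ on $[0,1]$,
\[
\E_je^{\lambda KX_z}\le\exp\bigl((1+2^{-j/4})\lambda K\,\E_jX_z\bigr).
\]
Use independence within each color and H\"older's inequality across the $K$ colors. This gives
\begin{equation}\label{eq:mgf}
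\E_je^{\lambda L_{j+1}(y)}\le\exp\bigl((1+2^{-j/4})\lambda L_j(y)\bigr).
\end{equation}

\smallskip
\noindent\emph{Step 2: All target points.}
Let $\Gamma_j$ be a $2^{-j}\ell_{j+1}^{m+1}$-net of $[-1,2]^m$. Then $\log\#\Gamma_j\le C(j+1)$, and \eqref{eq:Lbounds} gives
\[
S_{j+1}\le\max_{\Gamma_j}L_{j+1}+C2^{-j}\Vol A.
\]
By Jensen's inequality and \eqref{eq:mgf},
\[
\E_j\max_{\Gamma_j}L_{j+1}\le\frac1\lambda\log\sum_{y\in\Gamma_j}\E_je^{\lambda L_{j+1}(y)}
\le(1+2^{-j/4})S_j+C(j+1)2^{-j/4}.
\]
Consequently
\[
\E S_{j+1}\le(1+2^{-j/4})\,\E S_j+C(j+1)2^{-j/4}(1+\Vol A).
\]
Both error sequences are summable, so $\sup_j\E S_j\le C(1+\Vol A)$.

\smallskip
\noindent\emph{Step 3: The limit.}
The maps $F_j$ converge uniformly to $F$, and the supports of $p_j(x,\cdot)$ shrink uniformly to the origin. Hence every nonnegative $\chi\in C_c(\R^m)$ satisfies
\[
\int_A\chi\circ F\dd\Vol=\lim_{j\to\infty}\int\chi L_j\dd y\le\liminf_{j\to\infty}S_j\int\chi\dd y.
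\]
Thus $W_A\le\liminf_jS_j$, and Fatou's lemma completes the proof.
\end{proof}

\subsection{Proof of the density theorem}
\begin{proof}[Proof of Theorem~\ref{thm:density}]
Part (1) follows from Proposition~\ref{prop:expected}.

For (2), put $W_a=W_{B(a,1)}$ for $a\in Z_0$. Then $\E W_a\le\Lambda_0$ for a dimensional constant $\Lambda_0$. We must choose the $\xi_{j,z}$ so that all the $W_a$ are bounded at once.

Assign each $\xi_{j,z}$ to a point $b\in Z_0$ with $d(z,b)\le1$, and call the collection of variables assigned to $b$ the \emph{block} $b$. The function $W_a$ depends only on the blocks with $d(a,b)\le4$. Color $Z_0$ with $K$ colors as before. For each $a$, there is at most one such block of each color.

We fix the values of the blocks one color at a time. Suppose that some colors have been fixed, and that the integral of each $W_a$ over the remaining variables is at most $\Lambda$. Let $b$ be a block of the next color. Integrate the sum $\sum_{d(a,b)\le4}W_a$ over all later colors. The result is a nonnegative function of the block $b$ alone, with mean at most $K\Lambda$. Choose a value of the block at which this function is at most $K\Lambda$. After doing this for every block of the color, we recover the hypothesis with $K\Lambda$ in place of $\Lambda$.

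When all colors are fixed, $W_a\le K^K\Lambda_0$ for every $a$. Every unit ball is covered by at most $K$ of the balls $B(a,1)$, so (2) follows.
\end{proof}

\section{The packing estimate}

\begin{theorem}[Packing]\label{thm:packing}
For every $n\ge3$ and $\varepsilon>0$ there are $a\in(0,\frac1{10})$ and $\lambda\ge1$ with the following property. If $M^n$ satisfies $\Ric\ge-\lambda^{-1}$ and $\Sc\ge\lambda$, then an $a$-separated set has at most $\varepsilon a^{1-n}$ points in any ball of radius $3$.
\end{theorem}

This does not follow formally from \eqref{eq:growth}, because small balls may have very different volumes. Indeed, the Hausdorff dimension of a collapsed limit can exceed its rectifiable dimension \cite{PW2022}. Collapsed limits have Hausdorff dimension at most $n-1$ by \cite{CC1997}. What we need is a strict and uniform version of that bound.

\subsection{The Weitzenb\"ock obstruction}
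We include the short proof of the following case of a result of Antonelli \cite[Section~3]{Ant2026}.

\begin{lemma}\label{lem:nosplit}
Let $(M_i^n,x_i)$ satisfy $\Ric\ge-\varepsilon_i$ and $\Sc\ge\varepsilon_i^{-1}$, where $\varepsilon_i\downarrow0$. Then no pointed Gromov--Hausdorff limit of the sequence is isometric to a product $\R^{n-1}\times Y$.
\end{lemma}
\begin{proof}
Suppose otherwise. By \cite{CC1996}, there are harmonic functions $u^1,\dots,u^{n-1}$ on $B(x_i,2)$ with $|\nabla u^p|\le C$ such that the average of $|G-I|^2+|\hes u|^2$ over $B(x_i,2)$ tends to zero. Here $G^{pq}=\langle\nabla u^p,\nabla u^q\rangle$.

On the set $\{|G-I|<\frac12\}$, the Gram--Schmidt process gives orthonormal fields $e_1,\dots,e_{n-1}$. Their unit normal $e_n$ is defined up to sign. All $n$ fields satisfy $|\nabla e_p|\le C|\hes u|$. Multiplying a cutoff function of $|G-I|^2$ by a spatial cutoff, we obtain a function $\chi$ compactly supported in this set and in the open ball of radius $2$, with
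\[
0\le\chi\le1,\qquad |\nabla\chi|\le C(1+|\hes u|),
\]
and with $\chi=1$ on $B(x_i,1)\cap\{|G-I|\le\frac14\}$.

For a compactly supported vector field $X$,
\[
\int\Ric(X,X)=\int\bigl((\operatorname{div}X)^2-\operatorname{tr}(\nabla X\circ\nabla X)\bigr)\le(n+1)\int|\nabla X|^2.
\]
Apply this to $X=\chi e_p$, on the orientation double cover when $p=n$, and sum over $p$. We get $\int\chi^2\Sc\le C\Vol B(x_i,2)$. For large $i$ we also have $\int\chi^2\ge\frac12\Vol B(x_i,1)$. Bishop--Gromov comparison now gives $\varepsilon_i^{-1}\le C$, a contradiction.
\end{proof}

\subsection{The covering exponent of the limit spaces}
We work with $\RCD(0,N)$ spaces $(X,d,\mu)$ whose measure has full support. A single point is allowed. We use the following facts, for $N\ge2$.

\begin{enumerate}
\item[(R1)] Pointed $\RCD(0,N)$ spaces with $\mu(B(x,1))=1$ form a compact class for pointed measured Gromov--Hausdorff convergence. Limits of $N$-manifolds with $\Ric\ge-o(1)$ and normalized volume belong to this class \cite{GMS2015}.
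\item[(R2)] The function $\Theta(y,r)=\log\bigl(r^{-N}\mu(B(y,r))\bigr)$ is nonincreasing in $r$. If $T$ is the set of points at fraction $t$ along minimizing segments from $x$ to points of a compact set $A$, then $\mu(T)\ge t^N\mu(A)$ \cite{Stu2006}.
\item[(R3)] If $X$ contains a line, then $X=\R\times Y$ as a metric measure space, where $Y$ is $\RCD(0,N-1)$ \cite{Gig2013}.
\item[(R4)] If $\Theta(y,\cdot)$ is constant on $(0,\infty)$, then $X$ is a metric cone with vertex $y$ \cite{DG2016}.
\end{enumerate}

\begin{definition}
A family $\XX$ of $\RCD(0,N)$ spaces is \emph{$N$-admissible} if:
\begin{enumerate}
\item it is closed under multiplying $d$ and $\mu$ by positive constants;
\item it is closed under pointed measured limits, with arbitrary base points;
\item no member is isometric to a product $\R^{N-1}\times Y$.
\end{enumerate}
For $0<r\le1$, let $\NN(r)$ be the least positive integer such that every unit ball in every member can be covered by $\NN(r)$ balls of radius $r$.
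\end{definition}

By (R2), $\NN(r)\le Cr^{-N}$. Scale invariance gives $\NN(rr')\le\NN(r)\NN(r')$. Therefore the limit
\[
s(\XX)=\lim_{r\to0}\frac{\log\NN(r)}{\log(1/r)}
\]
exists.

\begin{proposition}\label{prop:exponent}
If $N\ge2$ is an integer and $\XX$ is $N$-admissible, then $s(\XX)<N-1$.
\end{proposition}
\begin{proof}
We use induction on $N$. Blowing up at the midpoint of a segment produces a line. So when $N=2$, every member is a point by (R3), and $s(\XX)=0$.

Let $N\ge3$, and suppose that $s=s(\XX)\ge N-1$. Constants in this proof may depend on $\XX$ and on parameters already fixed, but not on the member of $\XX$ or on $r$.

The family $\XX'=\{Y:\R\times Y\in\XX\}$ is $(N-1)$-admissible. By induction we can choose $\sigma$ with $1+s(\XX')<\sigma<N-1$. By (R3) we can then fix $\theta\in(0,\frac12)$ with the following property: in each member of $\XX$ that contains a line, every unit ball is covered by at most $\theta^{-\sigma}$ balls of radius $\theta/2$.

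\smallskip
\noindent\emph{Step 1: Good scales.}
Given $\Lambda>1$, call a point $y$ \emph{good at scale $\rho$} if at least one of the following holds:
\begin{enumerate}
\item[(a)] $y$ is the midpoint of a minimizing segment of length $2\Lambda\rho$;
\item[(b)] $\Theta(y,\rho/\Lambda)-\Theta(y,\Lambda\rho)\le1/\Lambda$.
\end{enumerate}
We claim that $\Lambda$ can be fixed so that, in every member of $\XX$,
\begin{equation}\label{eq:good}
\begin{gathered}
\text{the points of a ball $B(x,\rho)$ that are good at scale $\rho$}\\
\text{are covered by at most $\theta^{-\sigma}$ balls of radius $\theta\rho$.}
\end{gathered}
\end{equation}
Otherwise there are counterexamples $(X_i,x_i)$ with $\rho=1$ and $\Lambda_i\to\infty$. After passing to a subsequence, they converge to some $(X,x)$ in $\XX$, and the sets of good points converge to a nonempty compact set $G\subset B(x,1)$.

If $X$ contains a line, the choice of $\theta$ gives a contradiction for large $i$. If it does not, then (a) fails throughout $B(x_i,1)$ for large $i$. So $\Theta(y,\cdot)$ is constant for every $y\in G$, and every such $y$ is a cone vertex by (R4). Suppose that $y\ne y'$ are two vertices. The segment from $y'$ to $y$ extends beyond $y$, so two rays from the vertex $y$ make angle $\pi$ and form a line. Hence $G$ is a single point. One ball of radius $\theta$ then suffices for large $i$, which is again a contradiction. This proves \eqref{eq:good}.

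\smallskip
Let $\eta\in(0,\frac12)$ be a small constant, to be fixed in Step~3. Let $r=\theta^J$ with $J$ large, and put $h=\frac12r^{1-\eta/2}$. Given $X\in\XX$ and $x\in X$, let $S$ be the set of points of $B(x,2)$ that are midpoints of minimizing segments of length $2h$. We cover $B(x,1)$ by the sets
\begin{align*}
E_1&=B(x,r^{\eta/2}),\qquad E_2=B(S,r),\\
E_3&=\{y\in B(x,1):\mu(B(y,r))\le r^{N-2\eta}\mu(B(y,1))\},\\
E_4&=B(x,1)\setminus(E_1\cup E_2\cup E_3).
\end{align*}

\smallskip
\noindent\emph{Step 2: Points near long segments.}
The set $E_1$ is covered by $\NN(r^{1-\eta/2})$ balls of radius $r$. Let $\rho_0$ be the largest power of $\theta$ not exceeding $h/\Lambda$. For large $J$ we have $\rho_0\ge r$. Every point of $S$ is good at all scales $\rho\le\rho_0$. Cover $B(x,2)$ by $C\NN(\rho_0)$ balls of radius $\rho_0$, and apply \eqref{eq:good} repeatedly. This covers $S$ by $C\NN(\rho_0)(\rho_0/r)^\sigma$ balls of radius $r$. Hence $E_1\cup E_2$ is covered by $r^{-s_1-o(1)}$ balls of radius $2r$, where
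\[
s_1=\Bigl(1-\frac\eta2\Bigr)s+\frac\eta2\,\sigma<s.
\]

\smallskip
\noindent\emph{Step 3: Points of nearly minimal measure.}
For $y\in E_3$ we have $\Theta(y,r)-\Theta(y,1)\le2\eta J\log(1/\theta)$. If $y$ is not good at scale $\theta^i$, then $\Theta(y,\cdot)$ drops by more than $1/\Lambda$ across $[\theta^i/\Lambda,\Lambda\theta^i]$. For $0\le i<J$ these intervals have bounded overlap, and all but boundedly many of them lie in $[r,1]$. So for large $J$, the point $y$ fails to be good for at most $\beta J$ indices $i$. Here $\beta=C_1\eta$, and $C_1$ depends only on $\theta$ and $\Lambda$.

For $\beta\le\frac12$ there are at most $e^{H(\beta)J}$ possible sets of exceptional indices, where $H(\beta)=-\beta\log\beta-(1-\beta)\log(1-\beta)$. Fix one such set. Use \eqref{eq:good} at the other indices, and the definition of $\NN(\theta)$ at the exceptional ones. The corresponding points are covered by $\theta^{-\sigma J}\NN(\theta)^{\beta J}$ balls of radius $r$. Hence $E_3$ is covered by $r^{-s_2}$ such balls, where
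\[
s_2=\sigma+\frac{\beta\log\NN(\theta)+H(\beta)}{\log(1/\theta)}.
\]
Fix $\eta$ so small that $\beta\le\frac12$ and $s_2<N-1$.

\smallskip
\noindent\emph{Step 4: The remaining points.}
Apply (R2) with $A=B(x,2)$ and $t=1-r^{1-\eta}$. The resulting set $T\subset B(x,2)$ satisfies
\begin{equation}\label{eq:cut}
\mu(B(x,2)\setminus T)\le Nr^{1-\eta}\mu(B(x,2)).
\end{equation}
Suppose that $y'\in T$ and $d(x,y')\ge\frac12r^{\eta/2}$. The segment from $x$ through $y'$ continues for a length $(t^{-1}-1)d(x,y')\ge h$, so $y'\in S$. It follows that, for large $J$, the ball $B(y,r)$ misses $T$ whenever $y\in E_4$.

Choose a maximal subset of $E_4$ with mutual distances greater than $2r$. The $r$-balls about its points are disjoint and lie in $B(x,2)\setminus T$. Since these points are not in $E_3$, each ball has measure at least $3^{-N}r^{N-2\eta}\mu(B(x,2))$. By \eqref{eq:cut}, the set $E_4$ is covered by $Cr^{-(N-1-\eta)}$ balls of radius $2r$.

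\smallskip
Adding the three counts and letting $J\to\infty$, we obtain
\[
s\le\max\{s_1,\ s_2,\ N-1-\eta\}<s,
\]
a contradiction.
\end{proof}

\subsection{Proof of the packing estimate}
\begin{proof}[Proof of Theorem~\ref{thm:packing}]
Let $\XX$ consist of all pointed measured limits of sequences as in Lemma~\ref{lem:nosplit}, the measures being constant multiples of the volume. This family is invariant under scaling and under change of base point. It is closed under limits by a diagonal argument. By (R1) and Lemma~\ref{lem:nosplit}, it is $n$-admissible. Proposition~\ref{prop:exponent} provides $a\in(0,\frac1{10})$ with $\NN(a/9)\le\varepsilon a^{1-n}$.

A ball of radius $a/3$ contains at most one point of an $a$-separated set. So the required bound holds in every member of $\XX$. If no $\lambda$ worked for this $a$, a sequence of counterexamples with $\lambda\to\infty$ would subconverge to a member of $\XX$ that violates the bound.
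\end{proof}

\section{Walls and the parameter space}

Call two points of a set $E\subset M$ equivalent if they are joined by a finite chain in $E$ with steps of length at most $\frac14$. The equivalence classes are the \emph{clusters} of $E$. If $E\subset E'$, then each cluster of $E$ lies in a unique cluster of $E'$.

\begin{lemma}\label{lem:walls}
There are positive constants $\delta_n,c_n,D$, depending only on $n\ge3$, with the following property. Suppose that $\Ric\ge-\delta_n$ and $\Sc\ge1$. Then the metric $c_ng$ has $\Ric\ge-(n-1)$, and in this metric there are $1$-Lipschitz functions $w_0,\dots,w_{n-2}\ge0$ such that:
\begin{enumerate}
\item $\max_jw_j\ge1$ everywhere;
\item every cluster of $\{w_j\ge\frac14\}$ has diameter at most $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $a$ and $\lambda$ from Theorem~\ref{thm:packing} with $\varepsilon=\frac12(4K)^{1-n}$, and set $\delta_n=\lambda^{-2}$. We first work in the metric $\lambda^{-1}g$, to which that theorem applies. For $E\subset M$, let $\nu(E)$ be the largest number of points of $E$ in a ball of radius $3$. Choose a $1$-net $Z$ and an $a$-net $E_0$, so that $\nu(E_0)\le\varepsilon a^{1-n}$.

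Suppose that $E_j$ has been defined. By averaging over the radius, choose for each $z\in Z$ a number $\rho_{j,z}\in[1,2]$ such that at most $4a\nu(E_j)$ points $e\in E_j$ satisfy
\[
|d(e,z)-\rho_{j,z}|\le2a.
\]
Let $E_{j+1}$ consist of the points of $E_j$ that satisfy this inequality for some $z$. A ball of radius $3$ meets at most $K$ of these annuli, so $\nu(E_{j+1})\le4Ka\,\nu(E_j)$. Hence $\nu(E_{n-1})\le\frac12$, and $E_{n-1}$ is empty.

For $0\le j\le n-2$ define
\[
w_j(x)=a^{-1}\inf_{z\in Z}|d(x,z)-\rho_{j,z}|.
\]
Every $x$ is within distance $a$ of some $e\in E_0$, and $e\in E_j\setminus E_{j+1}$ for some $j\le n-2$. Then $w_j(e)\ge2$, so $w_j(x)\ge1$. This proves (1).

Consider a chain in $\{w_j\ge\frac14\}$ with steps of length at most $a/4$. None of the functions $d(\cdot,z)-\rho_{j,z}$ changes sign along it. Choosing $z$ at distance less than $1$ from its first point, we see that the chain stays in $B(z,2)$.

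Finally, multiply distances by $a^{-1}$. This gives the lemma with $c_n=(\lambda a^2)^{-1}$ and $D=4/a$.
\end{proof}

The next lemma is a polyhedral version of the Stein factorization.

\begin{lemma}\label{lem:complex}
Let $F\colon M\to\R^m$ be continuous. Suppose that the clusters of $F^{-1}(Q)$ have diameter at most $D$ whenever $\diam Q\le\frac1{10}$. Then there are a locally finite simplicial complex $P$ of dimension at most $m$ and a continuous map $\Phi\colon M\to P$ such that every fiber of $\Phi$ has diameter at most $D$ and lies in a fiber of $F$.
\end{lemma}
\begin{proof}
Triangulate $\R^m$ so finely that the open star $\St\tau$ of every simplex $\tau$ has diameter at most $\frac1{10}$. Take one copy of $\tau$ for each cluster $\mathcal C$ of $F^{-1}(\St\tau)$, and denote it by $(\tau,\mathcal C)$. If $\tau'$ is a face of $\tau$, then $\St\tau\subset\St\tau'$, so $\mathcal C$ lies in a unique cluster $\mathcal C'$ of $F^{-1}(\St\tau')$. Identify the face $\tau'$ of $(\tau,\mathcal C)$ with $(\tau',\mathcal C')$. These identifications are compatible with passing to smaller faces.

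We obtain a cell complex $P$ with a projection to $\R^m$ that embeds each closed cell. Its barycentric subdivision is a simplicial complex. It is locally finite, because distinct clusters of a set are at least $\frac14$ apart, so a bounded set $\mathcal C'$ contains only finitely many of them.

Given $x\in M$, let $\tau$ be the simplex containing $F(x)$ in its relative interior, and let $\mathcal C$ be the cluster of $F^{-1}(\St\tau)$ containing $x$. Define $\Phi(x)$ to be the point of $(\tau,\mathcal C)$ above $F(x)$. Every $x'$ close to $x$ belongs to $\mathcal C$. Thus $\Phi(x')$ lies in one of the finitely many cells having $(\tau,\mathcal C)$ as a face, and it projects to $F(x')$. This proves continuity. Each fiber of $\Phi$ has the form $F^{-1}(y)\cap\mathcal C$.
\end{proof}

\section{Waists and volume}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Put $m=n-k$ and $\rho=\min\{\Vol(\Omega)^{1/n},\kappa^{-1}\}$, with $\kappa^{-1}=\infty$ if $\kappa=0$. The metric $\rho^{-2}g$ has $\Ric\ge-(n-1)$. Apply Theorem~\ref{thm:density}(1) in this metric with $f=0$ and $A=\Omega$, and multiply the resulting map by $\rho$. We obtain a map $F$ that is $1$-Lipschitz for $g$ and satisfies
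\[
\Vol(\Omega\cap F^{-1}(U))\le C\bigl(\rho^k+\rho^{-m}\Vol\Omega\bigr)|U|\le CW|U|.
\]
The second estimate in \eqref{eq:width} follows from Lemma~\ref{lem:fibers}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
Take $F$ from Theorem~\ref{thm:width} with $\Omega=M$ and $\kappa=0$. For all small $\varepsilon$, the manifold has a triangulation in which each simplex is $C$-bi-Lipschitz to a regular Euclidean simplex of edge $\varepsilon$, with $C$ depending only on $n$; see \cite{BDG2018}. Move the values of $F$ at the vertices by less than $\varepsilon$ into general position, and extend affinely to a map $F'$. Then $|F'-F|\le C\varepsilon$.

A fiber $(F')^{-1}(y)$ meets each $n$-simplex in a convex polytope of dimension at most $k$, whose $k$-volume is at most $C\varepsilon^k$. The simplices it meets lie in $F^{-1}(B(y,C\varepsilon))$. By \eqref{eq:width} there are at most $CW\varepsilon^{-k}$ of them. So every fiber of $F'$ has $k$-volume at most $CW$.

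The fibers of a piecewise linear map in general position form a sweepout of $M$ by mod $2$ cycles; see \cite{Gut2007}. The min-max theorem of Almgren and Pitts \cite{Alm1965,Pit1981} produces a nonzero stationary integral $k$-varifold whose mass is at most the largest volume in the sweepout.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=n-2$. We work in the metric $c_ng$ of Lemma~\ref{lem:walls}, which changes the conclusions only by dimensional constants. Set
\[
f=\bigl(\min\{w_1,1\},\dots,\min\{w_m,1\}\bigr)\colon M\to[0,1]^m.
\]
Let $F$ be the small perturbation of $f$ given by Theorem~\ref{thm:density}(2). It is $n$-Lipschitz.

Let $Q\subset\R^m$ have diameter at most $\frac1{10}$. Each component of $f$ oscillates by at most $\frac3{10}$ on $F^{-1}(Q)$. If $w_j\ge1$ at some point of $F^{-1}(Q)$ for some $j\ge1$, then $w_j\ge\frac7{10}$ on all of $F^{-1}(Q)$. Otherwise $w_0\ge1$ on $F^{-1}(Q)$, by Lemma~\ref{lem:walls}(1). In both cases Lemma~\ref{lem:walls}(2) shows that the clusters of $F^{-1}(Q)$ have diameter at most $D$. Lemma~\ref{lem:complex} now provides $\Phi\colon M\to P$ with $\dim P\le n-2$.

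Let $\Sigma$ be a nonempty fiber of $\Phi$, let $x\in\Sigma$, and put $y=F(x)$. Then $\diam\Sigma\le D$ and $\Sigma\subset F^{-1}(y)$. Let $\Omega$ be the open ball of radius $D+\sqrt{c_n}+1$ about $x$. By Bishop--Gromov comparison it is covered by $C$ unit balls, so
\[
\Vol(\Omega\cap F^{-1}(U))\le C|U|\qquad\text{for all Borel sets }U\subset\R^{n-2}.
\]
Lemma~\ref{lem:fibers} gives $\HH^2(\Sigma)\le C$, which proves \eqref{eq:waist}. For $r\le\sqrt{c_n}$ we have
\[
B(\Sigma,r)\subset\Omega\cap F^{-1}(B(y,nr)),
\]
and therefore $\Vol B(\Sigma,r)\le Cr^{n-2}$. In the original metric, this is \eqref{eq:tube}.

Finally, suppose that $\Ric\ge0$, and let $r\ge1$ in the original metric. Then $B(\Sigma,r)\subset B(x,Cr)$, and \eqref{eq:growth} gives \eqref{eq:tube} in this range as well.
\end{proof}

\end{document}
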